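# Highly transitive linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a linear group admits a faithful highly transitive action if and only if it satisfies no mixed identity and is not a torsion group. There is no restriction on the field or on the cardinality of the group. In particular, $\mathrm{PSL}_n(\mathbb Z)$ is highly transitive for all $n\ge2$.

## 1. Introduction

A group is *highly transitive* if it acts faithfully on an infinite set, transitively on $n$-tuples of distinct points for every $n$. A group $\Gamma$ is *mixed identity free* (MIF) if for every nontrivial $w\in\Gamma*\langle t\rangle$ there is $g\in\Gamma$ with $w(g)\ne1$. A *linear group* is a subgroup of $\mathrm{GL}_d(K)$ for some field $K$.

Le Boudec and Matte Bon [LM, §2.4] list the elementary obstructions to high transitivity, notably mixed identities and missing finite subquotients. They then use confined subgroups to find a further obstruction. We show that for linear groups the elementary obstructions are the only ones.

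### Previous results

Margulis and Soifer [MS] constructed maximal subgroups of infinite index in all finitely generated linear groups that are not virtually solvable. Gelander and Glasner [GeG] determined which countable non-torsion linear groups have a faithful primitive action. For high transitivity, the best results known are of rank one type. They cover the following countable groups:

- acylindrically hyperbolic groups with trivial finite radical (Hull–Osin [HO]);
- groups with a minimal action of general type on a tree that is topologically free on the boundary (Fima–Le Maître–Moon–Stalder [FLMS]);
- unbounded, centre-free, Zariski dense subgroups of $\mathrm{SL}_2$ over a local field (Gelander–Glasner–Soifer [GGS]).

Garion and Glasner [GaG] raised the case of $\mathrm{SL}_n(\mathbb Z)$ and remarked that it might well have no highly transitive action. To my knowledge, no lattice in a simple Lie group of real rank at least two was known to be highly transitive.

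### New results

**Theorem A.** *For a linear group $\Gamma$, the following are equivalent.*

1. *$\Gamma$ is highly transitive.*
2. *$\Gamma$ has a faithful $n$-transitive action for every $n$.*
3. *$\Gamma$ is MIF and has an element of infinite order.*

*If these hold and $\Gamma$ is countable, then it has $2^{\aleph_0}$ non-isomorphic faithful highly transitive actions whose point stabilizers are free groups.*

**Corollary B.** *Let $G$ be an adjoint simple algebraic group over an algebraically closed field, and let $\Gamma\le G$ be Zariski dense and not torsion. Then $\Gamma$ is highly transitive in each of these cases:*

- *(a) $G$ has type $A$, $D$ or $E$;*
- *(b) the characteristic is zero and $\Gamma$ is torsion-free;*
- *(c) all elements of $\Gamma$ are semisimple.*

*In particular, the following groups are highly transitive:*

- *$\mathrm{PSL}_n(\mathbb Z)$ for $n\geq2$, and all its Zariski dense subgroups;*
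- *every irreducible lattice that is torsion-free or cocompact, in a nontrivial connected centre-free semisimple Lie group without compact factors;*
- *$\mathrm{PGL}_n(F)$ for $n\ge2$ and any field $F$ that is not algebraic over a finite field.*

The equivalence of (1) and (2) answers [HO, Question 6.2] for linear groups. For the remaining fields $\mathrm{PGL}_n(F)$ is torsion, so the last item settles the question on high transitivity of $\mathrm{PGL}_2(F)$ raised under [HO, Question 6.3].

Mixed identities do occur in lattices; see Tomanov [To]. In $\mathrm{PSp}_{2n}(\mathbb Z)$ with $n\ge2$, let $u$ be a transvection, and let $s$ act as $-1$ on one hyperbolic plane and as $1$ on its complement. Every vector $v$ is orthogonal to $sv$, so $[tut^{-1},stut^{-1}s]=1$ identically. Thus this group is not highly transitive, although its torsion-free subgroups of finite index are.

### Method

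Section 3 gives a dynamical criterion, which already covers $\mathrm{PSL}_n(\mathbb Z)$. We build a point stabilizer as an increasing union, following the scheme of [HO, §3]. The new point is that convergence of a Poincaré series with a small exponent survives each step and always leaves room for the next.

The criterion needs every nontrivial element to move some flag of one fixed type to an opposite flag. Related conditions appear in work on selfless $C^*$-algebras [Vi, LLV]. Sections 4 and 5 show that MIF provides such a type. Section 6 makes the type compatible with the contracting elements of $\Gamma$.

## 2. Mixed identities and the easy implication

We use two properties of a MIF group $\Gamma$.

**(M1)** No nontrivial $w\in\Gamma*\langle t\rangle$ vanishes on a finite-index subgroup, because $w(t^N)$ is again nontrivial. In particular, finite-index subgroups are MIF.

**(M2)** Two nontrivial normal subgroups intersect nontrivially, and no nontrivial normal subgroup is virtually solvable. Indeed, nontrivial elements $a,b$ of commuting normal subgroups would give the identity $[a,tbt^{-1}]=1$. If $a\ne1$ lay in a finite normal subgroup, then $[a,t]$ would contradict (M1).

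Clearly (1) implies (2) in Theorem A. The next argument is essentially that of [HO, Theorem 5.9].

*Proof that (2) implies (3).* Let $\Gamma\le \mathrm{GL}_d(K)$, and fix a prime $\ell>d$ different from the characteristic. Finite $\ell$-subgroups of $\Gamma$ are abelian, since they are completely reducible and their irreducible degrees over $\overline K$ are powers of $\ell$. By (2), every finite symmetric group is a subquotient of $\Gamma$. Hence $\Gamma$ is not locally finite. Torsion linear groups are locally finite, so $\Gamma$ is not torsion.

Let $w\in(\Gamma*\langle t\rangle)\setminus\Gamma$. After conjugation, $w=t^{e_n}g_n\cdots t^{e_1}g_1$, where $e_i=\pm1$ and $g_i\ne1$ whenever $e_i=-e_{i-1}$. Take a faithful $(n+1)$-transitive action, necessarily on an infinite set. Since $\Gamma$ contains no infinite alternating group, the Jordan–Wielandt theorem shows that its nontrivial elements have infinite support.

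We can therefore choose points $p_0,\dots,p_n$ such that the sets $\{p_{i-1},g_ip_{i-1}\}$ and $\{p_n\}$ are pairwise disjoint, and $g_ip_{i-1}\ne p_{i-1}$ whenever $g_i\ne1$. The conditions $t^{e_i}g_ip_{i-1}=p_i$ define a partial injection $t$ on $n$ points. If $g\in\Gamma$ extends it, then $w(g)p_0=p_n\ne p_0$. ∎

## 3. A dynamical criterion

Let $k$ be algebraically closed and complete for a nontrivial absolute value. Let $V=k^d$, $d\ge2$, carry a nondegenerate symmetric or skew-symmetric bilinear form $(\cdot,\cdot)$. We use maximum norms on $V$ and $\wedge^2V$, and the associated operator norms. Write $x\otimes y$ for the operator $v\mapsto(y,v)x$.

**Theorem 3.1.** *Let a countable group $\Gamma$ act irreducibly on $V$, preserving the form. Let $\mathcal S$ be the norm closure of $\{cg:c\in k,\ g\in\Gamma\}$ in $\mathrm{End}(V)$. Assume:*

- *(P) $\mathcal S$ contains a rank one operator $z\otimes z'$, and the Zariski closure $X$ of the cone $\{cgz:c\in k,\ g\in\Gamma\}$ is irreducible;*
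- *(T) for every $\gamma\ne1$, the function $x\mapsto(x,\gamma x)$ is not identically zero on $X$.*

*Then $\Gamma$ has $2^{\aleph_0}$ non-isomorphic faithful highly transitive actions with free point stabilizers.*

**Example.** Let $\mathrm{PSL}_n(\mathbb Z)$ act on $\mathfrak{sl}_n(\mathbb C)$ with the trace form. Then $-m^{-2}\mathrm{Ad}(1+mE_{12})\to E_{12}\otimes E_{12}$. The variety $X$ consists of the matrices $vf$, where $v$ is a vector, $f$ is a covector and $f(v)=0$. For $x=vf$ we have $(x,\gamma x)=f(\gamma v)f(\gamma^{-1}v)$. Neither factor vanishes identically unless $\gamma$ is scalar. So the theorem applies.

### 3.1. A measure on the limit set

Let $Y\subset X$ be the norm closure of the cone $\{cgz\}$. The set $\mathcal S$ is a semigroup closed under adjoints. By irreducibility, $(z',\gamma z')\ne0$ for some $\gamma$. Then $(z\otimes z')\gamma(z'\otimes z)$ is a nonzero multiple of $z\otimes z$. It follows that $x\otimes y\in\mathcal S$ for all $x,y\in Y$. So for nonzero $x,y\in Y$ there are $g_n\in\Gamma$ and $c_n\in k^\times$ with
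$$c_ng_n\to x\otimes y,\qquad c_ng_n^{-1}\to\pm\, y\otimes x. \tag{1}$$
Multiplying gives $c_n^2\,\mathrm{Id}\to\pm(x,x)\,y\otimes y$. Since $d\geq 2$, we get $c_n\to0$ and $(x,x)=0$. In particular $\Gamma$ is infinite.

The next lemma is an elementary version of Guivarc'h's regularity theorem for stationary measures [Gu].

**Lemma 3.2.** *There are a compactly supported probability measure $\nu$ on $Y\setminus\{0\}$ and constants $C>0$ and $0<s\le\frac12$ such that*
$$\nu\{x:\|Ax\|\le\varepsilon\|A\|\}\le C\varepsilon^{2s}$$
*for all nonzero $A\in\mathrm{End}(V)$ and all $\varepsilon>0$. Moreover, a linear or quadratic form that is not identically zero on $X$ is nonzero $\nu$-almost everywhere.*

*Proof.* Let $\mathcal Q$ be the space of restrictions of quadratic forms to $X$. The variety $X$ is irreducible and spans $V$, so $\{y\in Y:(z,y)\ne0\}$ is Zariski dense in $X$. Choose $y_1,\dots,y_m\in Y$ with $(z,y_i)=1$ such that $\|q\|=\max_i|q(y_i)|$ is a norm on $\mathcal Q$. Choose $0<r<1$ such that $|q(v)-q(y_i)|\le\|q\|/2$ for all $q\in\mathcal Q$ and all $v\in X$ with $\|v-y_i\|\le r$.

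Consider the complete metric space
$$Y_1=\{v\in Y:(z,v)=1,\ \|v\|\le1+\max_i\|y_i\|\}.$$
Take scalar multiples $A_i=y_i\otimes z+E_i$ of elements of $\Gamma$, and for $v\in Y_1$ put
$$f_i(v)=\frac{A_iv}{(z,A_iv)}=\frac{y_i+E_iv}{1+(z,E_iv)}.$$
If the $E_i$ are small enough, the denominators have absolute value in $[\frac12,2]$, and $f_i$ is a $\frac12$-Lipschitz map of $Y_1$ into the $r$-ball about $y_i$ in $Y_1$. Let $\nu$ be the law of $\lim_n f_{i_1}\cdots f_{i_n}(y_1)$, where the indices are independent and uniform. Then $\nu=\frac1m\sum_i(f_i)_*\nu$.

Put $p(\varepsilon)=\sup_{q\ne0}\nu\{|q|\le\varepsilon\|q\|\}$. Each map $q\mapsto q\circ A_i$ is a linear automorphism of $\mathcal Q$. So there is $M>1$ such that
$$|q(f_iv)|\le\varepsilon\|q\|\ \Longrightarrow\ |q(A_iv)|\le M\varepsilon\|q\circ A_i\|.$$
If $\varepsilon<\frac12$, the left side is impossible for an index $i$ with $|q(y_i)|=\|q\|$. Therefore $p(\varepsilon)\le(1-\frac1m)p(M\varepsilon)$. Iterating gives $p(\varepsilon)\le C\varepsilon^s$ for suitable $C$ and $s\in(0,\frac12]$.

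For a linear form $f$, the quantity $\|f^2\|^{1/2}=\max_i|f(y_i)|$ is a norm, hence comparable to $\|f\|$. Applying the estimate to the square of a row of $A$ of maximal norm gives the stated inequality. Letting $\varepsilon\to0$ gives the last assertion. ∎

### 3.2. Sparse subgroups

Put $\kappa(A)=\|\wedge^2A\|/\|A\|^2$. Call a subgroup $\Lambda\le\Gamma$ *sparse* if it is finitely generated and
$$\sum_{h\in\Lambda}\kappa(h)^s<\infty.$$
Call $p\in V$ *good* for $\Lambda$ if $\inf_{h\in\Lambda}\|hp\|/\|h\|>0$.

**Lemma 3.3.** *Let $\Lambda$ be sparse.*

*(a) For $\nu$-almost every $x$, all vectors in $\Gamma x$ are good.*

*(b) If $p,p'$ are good, there is $\eta>0$ such that the functional $(p,h\,\cdot)$ has norm greater than $\eta\|h\|$ for all $h\in\Lambda$, and $|(p,hp')|>\eta\|h\|$ for all but finitely many $h\in\Lambda$.*

*Proof.* For $A\in\mathrm{GL}(V)$, $p\in V$ and a linear map $R$ from $V$ to $V$ or to $k$, we have
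$$\|Ap\|\,\|RA\|\le\|A\|\,\|RAp\|+2\|R\|\,\|\wedge^2A\|\,\|p\|. \tag{2}$$
To see this, let $(Ap)_i$ be a largest coordinate of $Ap$, and let $\|v\|=1$. The vector $(Ap)_iAv-(Av)_iAp$ has norm at most $\|Ap\wedge Av\|\le2\|\wedge^2A\|\|p\|$. Apply $R$ and take the supremum over $v$.

(a) Fix $a\in\Gamma$, and put $\phi(h)=\|hax\|/\|h\|$. By Lemma 3.2, the event $\phi(h)\le\kappa(h)^{1/2}$ has probability $O(\kappa(h)^s)$. By Borel–Cantelli, for almost every $x$ it occurs for only finitely many $h$. Fix such an $x$.

Let $b$ range over a finite symmetric generating set of $\Lambda$. Inequality (2) with $A=h$, $R=b$ and $p=ax$ gives $\phi(bh)\ge\phi(h)-C'\kappa(h)$, with $C'$ independent of $h$ and $b$. So, outside a finite set $F\ni1$,
$$\phi(bh)\ge\phi(h)\bigl(1-C'\kappa(h)^{1/2}\bigr)\quad\text{and}\quad C'\kappa(h)^{1/2}\le\tfrac12 .$$
The product $\prod_{h\notin F}(1-C'\kappa(h)^{1/2})$ is positive, because $s\le\frac12$. In the Cayley graph, each $h\notin F$ is joined to one of the finitely many neighbours of $F$ by a simple path avoiding $F$. Multiplying the inequalities along this path bounds $\phi(h)$ below, uniformly in $h$. Since $\Gamma$ is countable, (a) follows.

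(b) The functional $(p,h\,\cdot)$ equals $(h^{-1}p,\cdot)$. Its norm is comparable to $\|h^{-1}\|$, and hence to $\|h\|$, since $h^{-1}$ is the adjoint of $h$. Now apply (2) to $A=h$, $R=(p,\cdot)$ and the vector $p'$. Divide by $\|h\|^2$ and use $\kappa(h)\to0$. ∎

**Lemma 3.4.** *Let $\Lambda$ be sparse and let $F\subset\Gamma\setminus\Lambda$ be finite. Suppose that $a_1\Lambda,\dots,a_r\Lambda$ are distinct and that $b_1\Lambda,\dots,b_r\Lambda$ are distinct. Then there is $g\in\Gamma$ such that, with $t_i=b_i^{-1}ga_i$, the group $\Lambda'=\langle\Lambda,t_1,\dots,t_r\rangle$ is sparse, is disjoint from $F$, and is the free product of $\Lambda$ and a free group with basis $t_1,\dots,t_r$.*

Note that $ga_i\Lambda'=b_i\Lambda'$ for all $i$.

*Proof.* By (T) and Lemmas 3.2 and 3.3, we can choose $x,y\in Y$ such that:

- all vectors in $\Gamma x\cup\Gamma y$ are good;
- $(x,\gamma x)\ne0$ and $(y,\gamma y)\ne0$ for all $\gamma\ne1$;
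- $(x,\gamma y)\ne0$ for all $\gamma$.

Attach vectors to the letters $\tau\in\{t_i^{\pm1}\}$ by $p_{t_i}=b_i^{-1}x$ and $p_{t_i^{-1}}=a_i^{-1}y$. For $h\in\Lambda$, the elements $b_ihb_j^{-1}$ and $a_iha_j^{-1}$ are nontrivial unless $i=j$ and $h=1$. So $(p_\tau,hp_{\tau'})\ne0$ unless $\tau=\tau'$ and $h=1$. By Lemma 3.3(b), there is $0<\eta<1$ such that
$$\|hp_\tau\|>\eta\|h\|,\qquad\|(p_\tau,h\,\cdot)\|>\eta\|h\|,\qquad|(p_\tau,hp_{\tau'})|>\eta\|h\| \tag{3}$$
for all letters and all $h\in\Lambda$, except that the third inequality excludes the case $\tau=\tau'$, $h=1$.

Let $\varepsilon>0$ be small. Take $g=g_n$ and $c=c_n$ from (1), with $n$ so large that for each letter $\tau$,
$$|c|\le\varepsilon,\qquad \|\wedge^2(c\tau)\|\le\varepsilon,\qquad c\tau=\pm\, p_\tau\otimes p_{\tau^{-1}}+E_\tau\ \text{ with }\|E_\tau\|\le\varepsilon .$$
Consider a reduced word $w=h_0\tau_1h_1\cdots\tau_lh_l$ with $l\ge1$ and $h_j\in\Lambda$. Here reduced means that $h_j\ne1$ whenever $\tau_{j+1}=\tau_j^{-1}$. We claim that, with $\theta=\eta^2/4$,
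$$\|c^lw\|\ge\theta^l\prod_{j=0}^l\|h_j\|. \tag{4}$$

Put $R=1+\max_\tau\|p_\tau\|$. If $\|v\|\le R$ and $|(p_{\tau^{-1}},hv)|\ge\frac\eta2\|h\|$, then
$$c\tau hv=\zeta(p_\tau+e)\quad\text{with}\quad|\zeta|\ge\tfrac\eta2\|h\|,\quad\|e\|\le2R\varepsilon/\eta .$$
By the second inequality of (3), some unit vector $v$ satisfies this hypothesis for $(\tau_l,h_l)$. By the third, the resulting vector $p_{\tau_l}+e$ satisfies it for $(\tau_{l-1},h_{l-1})$, and so on. By the first, the last vector obtained satisfies $\|h_0(p_{\tau_1}+e)\|\ge\frac\eta2\|h_0\|$. The smallness of $\varepsilon$ needed here does not depend on $w$. This proves (4).

Elements of $\Gamma$ have determinant $\pm1$, hence norm at least $1$. For $\varepsilon<\theta$, (4) therefore gives $\|w\|\ge\theta/\varepsilon$. So for small $\varepsilon$ no such $w$ lies in $F\cup\{1\}$. This gives the free product decomposition and disjointness from $F$.

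Finally, (4) gives $\kappa(w)\le(\varepsilon/\theta^2)^l\prod_j\kappa(h_j)$. With $Z=\sum_{h\in\Lambda}\kappa(h)^s$, we obtain
$$\sum_{w\in\Lambda'}\kappa(w)^s\le Z\sum_{l\ge0}\bigl(2rZ(\varepsilon/\theta^2)^s\bigr)^l,$$
which is finite for small $\varepsilon$. ∎

**Lemma 3.5.** *If $\Lambda$ is sparse, every $\gamma\ne1$ has a conjugate outside $\Lambda$.*

*Proof.* Take a good $x\in Y$ with $(x,\gamma x)\ne0$, and apply (1) with $y=x$. Then $c_n^2g_n^{-1}\gamma g_n\to\pm(x,\gamma x)\,x\otimes x$. This operator is nonzero and kills $x$. Since $x$ is good, $g_n^{-1}\gamma g_n\notin\Lambda$ for large $n$. ∎

### 3.3. Proof of Theorem 3.1

Enumerate the following tasks: one for each $\gamma\ne1$, and one for each pair of tuples $(a_i),(b_i)$ in $\Gamma$ of the same finite length. We construct increasing sparse subgroups $\Lambda_n$ and increasing finite sets $F_n$ with $F_n\cap\Lambda_n=\emptyset$. Start with $\Lambda_0=1$ and $F_0=\emptyset$.

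For the task $\gamma$, add to $F_n$ a conjugate of $\gamma$ outside $\Lambda_n$. For the task $(a_i),(b_i)$, enlarge $\Lambda_n$ by Lemma 3.4 if its hypothesis holds, and otherwise do nothing.

The union $\Lambda$ is a free group and contains no nontrivial normal subgroup of $\Gamma$. So $\Gamma$ acts faithfully on $\Gamma/\Lambda$, which is therefore infinite. Tuples that are distinct modulo $\Lambda$ were distinct modulo every $\Lambda_n$. Hence the action is highly transitive.

After each task we may also apply Lemma 3.4 with $r=1$ and $a_1=b_1=1$. We can either adjoin the resulting $g$ to $\Lambda_n$ or put it in $F_n$. These choices give $2^{\aleph_0}$ different subgroups, and each conjugacy class of subgroups is countable. ∎

## 4. The generic Bruhat cell of a conjugacy class

Let $G\neq1$ be a connected adjoint semisimple group over an algebraically closed field $k$. Fix a pinning, with Borel subgroup $B=TU$, opposite unipotent group $U^-$, roots $\Phi$, simple roots $S$ and Weyl group $W$. We identify $S$ with the Dynkin diagram. Then
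$$\tilde G:=\mathrm{Aut}(G)=G\rtimes\mathrm{Aut}(S)=\bigsqcup_{w\in\tilde W}BwB,\qquad\tilde W=W\rtimes\mathrm{Aut}(S).$$
Diagram automorphisms have length zero. We give $\mathfrak a=\mathbb R\Phi$ a $\tilde W$-invariant inner product.

For $J\subset S$, let $\Phi_J$ and $W_J$ be the corresponding root system and Weyl group. Let $w_J$ be the longest element of $W_J$, and let $\iota_J=-w_J|_J$ be the opposition involution. Let $H_J$ be the group generated by the root subgroups $U_\alpha$, $\alpha\in\Phi_J$. Put $w_0=w_S$ and $\iota=-w_0$.

For $\gamma\in\tilde G$, let $C_\gamma$ be its $G$-conjugacy class and $\sigma_\gamma$ its image in $\mathrm{Aut}(S)$. Since $C_\gamma$ is irreducible, a unique cell $Bw_\gamma B$ meets it in a dense open set. Every other cell meeting $C_\gamma$ lies in the closure of this one, so has smaller length. Define
$$I_\gamma=\{\alpha\in S:w_\gamma\alpha>0\},\qquad D_\gamma=S\setminus I_\gamma,\qquad\pi_\gamma=\iota\sigma_\gamma .$$
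We drop the subscript when $\gamma$ is fixed. The set $D_\gamma$ is the opposition diagram of [PV]. The next lemma is essentially known [CLT, PV].

**Lemma 4.1.**

*(a) The element $w$ fixes $I$ pointwise, $w=-\pi w_I$, and $\pi|_I=\iota_I$.*

*(b) If $J\supset I$ is $\pi$-stable, then $\iota_J(I)=I$. In particular $\iota(I)=I$.*

*(c) If $\gamma\ne1$, then $D\ne\emptyset$.*

*Proof.* (a) Let $\alpha\in I$ and $s=s_\alpha$. Conjugating an element of $C\cap BwB$ by a representative of $s$ gives an element of
$$BsB\cdot BwsB\subset BswsB\cup BwsB.$$
The last cell is too long to meet $C$, and $\ell(sws)\ge\ell(w)$. Hence $sws=w$, and so $w\alpha=\alpha$.

For $\beta\in D$, the root $ww_I\beta$ lies in $w\beta+\mathbb ZI$, and $w\beta$ is a negative root outside $\Phi_I$. So $ww_I\beta$ is negative. Thus $ww_I$ makes every simple root negative, and $ww_I=w_0\sigma=-\pi$. Restricting to $I$ gives $\pi|_I=\iota_I$.

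(b) Put $z=w_0\sigma$ and $I'=\iota_J(I)$. The element $z$ commutes with $w_I$ and $w_J$. Lengths add in the factorization $w=(zw_J)(w_Jw_I)$. The reversed product is $w_{I'}z$, which has the same length as $w$, so lengths add there too. Factor an element of $C\cap BwB$ accordingly and reverse the factors. This shows that $C$ meets $Bw_{I'}zB$. Hence $w_{I'}z=w$, and $I'=I$.

(c) If $I=S$, then $w=1$. So $\gamma$ lies in every Borel subgroup, and $\gamma=1$. ∎

Let $\Sigma_\gamma$ be the set of elements of $C_\gamma$ that centralize $H_{I_\gamma}$. Results like the next one are known for spherical classes; compare [Ca]. We need it for all classes, in all characteristics.

**Lemma 4.2.** *The $U$-conjugates of elements of $\Sigma_\gamma$ are dense in $C_\gamma$, and so are the $U^-$-conjugates. Consequently, a nonzero weight vector in $k[C_\gamma]$ fixed by $U$ or by $U^-$ has weight orthogonal to $I_\gamma$.*

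*Proof.* Let $P=LQ$ be the standard parabolic subgroup whose Levi factor $L$ has roots $\Phi_I$. Let $Q^-$ be the opposite unipotent radical. Since $w$ fixes $I$ pointwise, we can adjust a representative $n$ of $w$ by an element of $T$ so that it centralizes $H_I$. It normalizes $L$ and interchanges $Q$ and $Q^-$. On the open set $\Omega=QnLQ=nQ^-LQ$, define a morphism $\phi:\Omega\to L$ by $\phi(q_1nlq_2)=l$.

If $\phi(c)$ lies in the Bruhat cell of $L$ indexed by $v\in W_I$, then $c\in BwvB$, and $\ell(wv)=\ell(w)+\ell(v)$. Hence $\phi(C\cap\Omega)\subset B\cap L$. The map $\phi$ commutes with conjugation by $H_I$. So $\phi(C\cap\Omega)$ lies in every Borel subgroup of $L$, which gives
$$\phi(C\cap\Omega)\subset Z(L)\subset T. \tag{5}$$

Let $c\in C\cap BwB$. After conjugating by an element of $Q$, we have $c=nlu$ with $l\in Z(L)$ and $u\in Q$. Replace $n$ by $nl$, so that $c=nu$. We show that $u$ centralizes $H_I$.

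For $v\in Q^-$, put $v'=n^{-1}v^{-1}n\in Q$. For $v$ in a Zariski neighbourhood of $1$, the element $\phi(v^{-1}cv)$ is the $L$-component of $v'\cdot uvu^{-1}\in Q^-LQ$. Differentiating (5) at $v=1$ gives
$$\mathrm{pr}_{\mathfrak l}\bigl(\mathrm{Ad}(u)\mathfrak q^-\bigr)\subset\mathfrak t,$$
where the projection is along $\mathfrak q^-\oplus\mathfrak q$.

For $\alpha\in\Phi_I$, let $e_\alpha^*\in\mathfrak g^*$ be the coordinate of the root space $\mathfrak g_\alpha$. We have just shown that $e_\alpha^*\circ\mathrm{Ad}(u)$ vanishes on $\mathfrak q^-$. It agrees with $e^*_\alpha$ on $\mathfrak p$, because $Q$ acts trivially on $\mathfrak p/\mathfrak q$. Thus $u$ fixes all these $e_\alpha^*$.

Their common stabilizer in $Q$ is closed and normalized by $T$. It is therefore generated by the root subgroups $U_\beta$ that it contains [Bo, 14.4]. Take such a $\beta$ and $\alpha\in\Phi_I$, and let $r$ be maximal with $\alpha-r\beta\in\Phi$. Chevalley's formula gives
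$$e_\alpha^*\bigl(\mathrm{Ad}(u_\beta(t))e_{\alpha-r\beta}\bigr)=\pm t^r$$
in every characteristic. So $r=0$. Applying this also to $-\alpha$, we find that $\alpha+\beta$ is not a root. Hence $U_\beta$ commutes with $U_\alpha$. This proves that $c\in\Sigma_\gamma$.

The statement for $U^-$ follows by conjugating with $w_0$, which normalizes $H_I$. Finally, a weight vector as in the statement is nonzero at some point of $\Sigma_\gamma$. That point is fixed by $\alpha^\vee(k^\times)$ for each $\alpha\in I$, so the weight is orthogonal to $I$. ∎

**Lemma 4.3.** *Let $\gamma,\delta\in\tilde G$ and $J=I_\gamma\cup I_\delta$. Let $F$ be a regular function on $C_\gamma\times C_\delta$, invariant under simultaneous conjugation by $G$.*

*(a) If $J=S$, then $F$ is constant.*

*(b) If $F$ vanishes on $\dot v\Sigma_\gamma\dot v^{-1}\times\Sigma_\delta$, where $\dot v\in H_J$ represents an element of $W_J$, then $F=0$.*

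*Proof.* Suppose $F\ne0$. Let $M\subset k[C_\gamma]$ and $N\subset k[C_\delta]$ be the smallest subspaces with $F\in M\otimes N$. They are finite-dimensional $G$-modules, and $F$ identifies $N$ with $M^*$. Let $\chi$ be a maximal weight of $M$. Then $U$ fixes $M_\chi$, and $U^-$ fixes $N_{-\chi}$. By Lemma 4.2, $\chi\perp J$.

If $J=S$, all maximal weights of $M$ are zero. Then $M$ and $N$ are trivial modules and consist of constants. This proves (a).

For (b), let $F_\chi\ne0$ be the component of $F$ in $M_\chi\otimes N_{-\chi}$. It is invariant under $U\times U^-$. By Lemma 4.2 it does not vanish identically on $\Sigma_\gamma\times\Sigma_\delta$. Since $\chi$ is maximal and orthogonal to $J$, the group $H_J$ fixes $M_\chi$ pointwise. So $F_\chi$ does not vanish identically on $\dot v\Sigma_\gamma\dot v^{-1}\times\Sigma_\delta$ either. This set is stable under $T\times1$. If $F$ vanished on it, so would its weight component $F_\chi$. ∎

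## 5. The diagrams of a MIF group have a common node

For $\Gamma\le\tilde G$, put
$$E(\Gamma)=\bigcap_{\gamma\in\Gamma\setminus\{1\}}D_\gamma .$$

**Proposition 5.1.** *If $G$ is simple and $\Gamma\le\tilde G$ is MIF, then $E(\Gamma)\ne\emptyset$.*

We number the nodes as in Bourbaki. Lemma 4.1 gives two rules.

**(R1)** Each connected component of $I$ is $\pi$-stable, and $\pi$ acts on it by its opposition involution. In particular, a component fixed pointwise by $\pi$ is not of type $A_r$ with $r\ge2$, $D_{2r+1}$ or $E_6$.

**(R2)** Suppose that $\{a\}$ is a component of $I$, and that $b$ is a $\pi$-fixed node joined to $a$ by a simple bond. Then $b$ has a second neighbour in $I$. Otherwise $\iota_{I\cup\{b\}}$ would send $a$ to $b$.

**Lemma 5.2.** *For simple $G$ there is a node $j$ such that each $\gamma\ne1$ satisfies one of the following:*

- *(i) $j\in D_\gamma$;*
- *(ii) $D_\gamma$ is a single $\iota$-orbit;*
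- *(iii) $G$ has type $D_4$, $\sigma_\gamma$ has order $3$, and $I_\gamma=\{2\}$.*

*In type $D_4$ we can take $j=2$.*

*Proof.* In rank at most two any $j$ works. Otherwise take $j=2$ in the classical types and $j=1$ in the exceptional types. Suppose $j\in I$, and let $I_0$ be its component. Recall that $D$ is nonempty and $\iota$-stable.

*Classical types.* In type $A_n$ with $\pi\ne1$, (R1) gives $I_0\supset\{2,\dots,n-1\}$, so (ii) holds. In type $D_4$ with $\pi$ of order $3$, (R1) gives (iii).

In the remaining cases we may assume that $\pi$ fixes every node, except possibly $n-1$ and $n$ in type $D_n$. By (R2) with $b=1$, we have $I_0\ne\{2\}$. By (R1), $I_0$ is then not a diagram of type $A$ fixed pointwise. This excludes type $A_n$, and in the other types it forces $I_0\supset\{2,\dots,n\}$. So $D=\{1\}$.

*Type $F_4$.* By (R1), either $D=\{4\}$ or $I_0=\{1\}$. In the second case $3\in I$ by (R2), and $\{3\}$ is a component by (R1). This contradicts (R2) with $b=4$.

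*Type $E_n$.* If $\pi\ne1$, then $n=6$ and $I_0$ contains $1$ and $6$, so $D=\{2\}$. If $\pi=1$, then (R1) shows that either $n=8$ and $D=\{8\}$, or $I_0=\{1\}$. In the second case $4\in I$ by (R2), and $\{4\}$ is a component by (R1). This contradicts (R2) with $b=2$. ∎

*Proof of Proposition 5.1.* Fix a faithful linear representation of $\tilde G$. For nontrivial $\gamma,\delta\in\Gamma$, put $\Pi=\langle\gamma\rangle*\langle\delta\rangle$. Each $r\in\Pi$ has a value $r(c,d)$ at each $(c,d)\in C_\gamma\times C_\delta$. The coefficients of the characteristic polynomial of $r(c,d)$ are invariant functions, so Lemma 4.3 applies to them.

The group $\Pi$ embeds in $\Gamma*\langle t\rangle$ as $\langle\gamma,t\delta t^{-1}\rangle$. By (M1), no $r\ne1$ is identically trivial on $C_\gamma\times C_\delta$. By Kolchin's theorem, groups of unipotent matrices of a given size are nilpotent of bounded class. Therefore:

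> (∗) A subgroup of $\Pi$ whose elements take only unipotent values is nilpotent.

Recall also that $\Pi$ has no nontrivial solvable normal subgroup unless $\gamma$ and $\delta$ are both involutions.

**Step 1: $D_\gamma\cap D_\delta\ne\emptyset$.** Suppose otherwise. By Lemma 4.3(a), the characteristic polynomial of $r(c,d)$ does not depend on $(c,d)$. Every automorphism of $G$ normalizes a Borel subgroup [St, 7.2]. So some pair $(c_0,d_0)$ lies in the solvable group $B\rtimes\mathrm{Aut}(S)$. The kernel of evaluation at this pair is nilpotent by (∗). Thus $\Pi$ is solvable, and $\gamma,\delta$ are involutions.

Let $Z$ be the identity component of the Zariski closure of $\langle\gamma\delta\rangle$. It is a torus, possibly times $\mathbb G_a$ in characteristic zero. So it is divisible, and $\delta$ inverts it. Choose $m\geq 1$ with $(\gamma\delta)^m\in Z$, and $z\in Z$ with $z^{2m}=(\gamma\delta)^{-m}$. Then $d_1=z^{-1}\delta z=\delta z^2$ satisfies $(\gamma d_1)^m=1$. Hence $(cd)^m$ is unipotent for all $(c,d)$. In positive characteristic, a fixed power of $cd$ is then always trivial, which is a contradiction.

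In characteristic zero, let $\mathfrak m\subset\mathfrak g$ be the common $(-1)$-eigenspace of $\gamma$ and $d_1$. The group $\langle\gamma,d_1\rangle$ is finite, and $\mathfrak m$ is zero or an isotypic component for a character of order two. So the Killing form is nondegenerate on $\mathfrak m$. For $X\in\mathfrak m$, the element
$$(\gamma\, e^{-\xi X}d_1e^{\xi X})^m=e^{2m\xi X}\in G(k[[\xi]])$$
is unipotent. Its adjoint trace is therefore constant, and so $\mathrm{tr}\bigl((\mathrm{ad}X)^2\bigr)=0$. It follows that $\mathfrak m=0$.

Taking orthogonal complements gives $\mathfrak g=\mathfrak g^\gamma+\mathfrak g^{d_1}$. So the product of the centralizers of $\gamma$ and $d_1$ is dense in $G$. Therefore $(\gamma gd_1g^{-1})^m=1$ for all $g\in G$, again a contradiction.

**Step 2: reduction to triality.** If some $\gamma\in\Gamma$ satisfies (ii), then Step 1 and $\iota$-stability give $D_\gamma\subset E(\Gamma)$. If all nontrivial elements satisfy (i), then $j\in E(\Gamma)$. So assume that the type is $D_4$, that no element satisfies (ii), and that some $\gamma\in\Gamma$ satisfies (iii).

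We claim that $3\in E(\Gamma)$. Suppose that $3\in I_\delta$ for some $\delta\in\Gamma\setminus\{1\}$. Then $\delta$ must satisfy (i), so $2\notin I_\delta$. By (R2), a second end node lies in $I_\delta$, say $4$. By (R1), $\pi_\delta=\sigma_\delta$ fixes $3$ and $4$. Hence $\delta\in G$.

**Step 3: an identity in the triality case.** Put
$$r=\bigl[[\delta,\gamma\delta\gamma^{-1}],\gamma^2\delta\gamma^{-2}\bigr]^2\in\Pi .$$
Since $\gamma$ has order at least $3$, the three conjugates of $\langle\delta\rangle$ appearing here generate their free product. So $r\ne1$.

Choose $v\in W_{\{2,3\}}$ with $v\alpha_2=\alpha_3$, and let $(c,d)\in\dot v\Sigma_\gamma\dot v^{-1}\times\Sigma_\delta$. Let $M$ be the centralizer in $G$ of $\alpha_3^\vee(k^\times)$. It is connected and reductive. It has three simple factors of type $A_1$, with roots $\pm\alpha_0,\pm\alpha_1,\pm\alpha_4$, where $\alpha_0$ is the highest root. The element $d$ lies in $M$ and centralizes the factor of $\alpha_4$.

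The element $c$ centralizes $\alpha_3^\vee(k^\times)$, so it normalizes $M$. After multiplication by an element of $M$, it gives an element of $\tilde W$ that fixes $\alpha_3$ and permutes $\alpha_0,\alpha_1,\alpha_4$. These four roots span $\mathfrak a$, and this element has order divisible by $3$. So $c$ permutes the three factors cyclically.

Each factor is therefore centralized by one of $d$, $cdc^{-1}$ and $c^2dc^{-2}$. Their double commutator is central in $[M,M]$, and this centre has exponent at most $2$. Thus $r(c,d)=1$.

By Lemma 4.3(b), all elements of the normal closure of $r$ take only unipotent values on $C_\gamma\times C_\delta$. By (∗), this is a nontrivial nilpotent normal subgroup of $\Pi$. That is impossible, since $\gamma$ is not an involution. ∎

## 6. Constructing the representation

Let $G$ again be semisimple. Call $\Gamma\le\tilde G$ *full* if $\Gamma^\circ=\Gamma\cap G$ is Zariski dense in $G$ and $\Gamma$ permutes the simple factors of $G$ transitively.

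**Proposition 6.1.** *Let $\Gamma\le\tilde G$ be countable, full and not torsion, with $E=E(\Gamma)\ne\emptyset$. Then $\Gamma$ has a representation satisfying the hypotheses of Theorem 3.1.*

### 6.1. The field

Some element of $\Gamma^\circ$ has an adjoint eigenvalue $\zeta$ that is not a root of unity. In positive characteristic, any element of infinite order will do. In characteristic zero, $\Gamma^\circ$ contains a free group of rank two by the Tits alternative. Suppose all eigenvalues in this group were roots of unity. They have bounded degree over a finitely generated field, so they would have bounded order. The Zariski closure of the free group would then contain no nontrivial torus and would be virtually unipotent, which is absurd.

Zariski density and the sets $D_\gamma$ are unaffected by extensions of algebraically closed fields. So we may first take $k$ countable. The subfield generated by $\zeta$ has an absolute value with $|\zeta|\ne1$; for algebraic $\zeta$ this is Kronecker's theorem. Extend it to $k$, using an embedding in $\mathbb C$ in the archimedean case. Now replace $k$ by its completion, which is algebraically closed.

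### 6.2. The limit cone

For $a\in T$, define $\log a\in\mathfrak a$ by $\langle\chi,\log a\rangle=\log|\chi(a)|$ for all characters $\chi$. Write $\mu^+$ for the dominant $W$-conjugate of $\mu\in\mathfrak a$. Every $g\in G$ can be written as
$$g=p\,au\,p^{-1}, \tag{6}$$
where $p\in G$, $a\in T$, $\log a$ is dominant, and $u$ is unipotent and commutes with $a$. Put $\lambda(g)=\log a$. The spectral radius of $g$ on the irreducible module $V_\chi$ of highest weight $\chi$ is $e^{\langle\chi,\lambda(g)\rangle}$.

Let $\mathcal L$ be the closure of $\mathbb R_{\ge0}\lambda(\Gamma^\circ)$. This is Benoist's limit cone [Be]. It is nonzero by §6.1. It is invariant under $\iota$ and under the image $A$ of $\Gamma$ in $\mathrm{Aut}(S)$. Over $\mathbb R$, its convexity is due to Benoist; we include a proof valid for our field.

**Lemma 6.2.** *The cone $\mathcal L$ is convex. Moreover, $(\lambda-w_\gamma\lambda)^+\in\mathcal L$ for all $\lambda\in\mathcal L$ and $\gamma\in\Gamma$.*

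*Proof.* Call a sequence $b_n\in G$ *slow* if $\|b_n^{\pm1}\|\le e^{o(n)}$ in every representation. Bounded sequences and powers of a unipotent element are slow, and so are products of slow sequences. We first show:

> If $g_n=b_na^nb_n'\in\Gamma^\circ$, with $a\in T$ and $b_n,b'_n$ slow, then $\mu=(\log a)^+$ lies in $\mathcal L$.

On each $V_\chi$ we have $\frac1n\log\|g_n\|\to\langle\chi,\mu\rangle$. Let $\omega_\alpha$ be the fundamental weights. Choose $N\geq1$ such that all $N\omega_\alpha$ are characters of $T$, and put $\chi_0=N\sum_\alpha\omega_\alpha$. By Burnside's theorem, a finite set $F\subset\Gamma^\circ$ spans $\mathrm{End}(V_{\chi_0})$. Hence there are $c>0$ and $f_n\in F$ with $|\mathrm{tr}(f_ng_n)|\ge c\|g_n\|$ on $V_{\chi_0}$.

Put $\mu_n=\lambda(f_ng_n)/n$. Comparing the spectral radius with the trace and with the norm gives
$$\liminf\langle\chi_0,\mu_n\rangle\ge\langle\chi_0,\mu\rangle,\qquad\limsup\langle\omega_\alpha,\mu_n\rangle\le\langle\omega_\alpha,\mu\rangle\quad(\alpha\in S).$$
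So $\mu_n\to\mu$, which proves the assertion.

Now write $g=p\,au\,p^{-1}$ and $h=q\,a'u'q^{-1}$ in $\Gamma^\circ$ as in (6). By density there is $f\in\Gamma^\circ$ with $p^{-1}fq=v^-tv^+\in U^-TU$. The sequences $a^nv^-a^{-n}$ and $a'^{-n}v^+a'^n$ are bounded. So the assertion applies to $g^nfh^n$, with torus element $aa'$. Thus $\lambda(g)+\lambda(h)\in\mathcal L$. Replacing $g,h$ by powers and taking limits gives convexity.

Similarly, choose $f\in\Gamma^\circ$ with $p^{-1}f\gamma f^{-1}p=u_1\dot wu_2$, where $u_1,u_2\in U$ and $\dot w$ represents $w_\gamma$. The sequences $a^{-n}u_ia^n$ are bounded. So the assertion applies to $g^{-n}(f\gamma f^{-1})g^n\gamma^{-1}\in\Gamma^\circ$, with torus element $a^{-1}w_\gamma(a)$. This gives $(w_\gamma\lambda(g)-\lambda(g))^+\in\mathcal L$. Apply $\iota$, and use homogeneity and continuity. ∎

The set $E$ is invariant under $\iota$ and $A$, so it meets every component of $S$. Hence $\psi=\sum_{\alpha\in E}\omega_\alpha$ pairs positively with every nonzero dominant vector. Let $\lambda$ be the unique point of smallest norm in the nonempty closed convex set
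$$\{\mu\in\mathcal L:\langle\psi,\mu\rangle\ge1\}.$$
By uniqueness, $\lambda$ is fixed by $\iota$ and $A$.

Let $\gamma\in\Gamma\setminus\{1\}$ and $I=I_\gamma$. Lemma 4.1(a) gives $w_\gamma\lambda=-w_I\lambda$. So $\mu=\frac12(\lambda+w_I\lambda)$ satisfies $\mu^+\in\mathcal L$. Since $\psi$ is dominant and fixed by $w_I$,
$$\langle\psi,\mu^+\rangle\ge\langle\psi,\mu\rangle=\langle\psi,\lambda\rangle\ge1.$$
Minimality gives $\|\mu\|\ge\|\lambda\|$, which forces $w_I\lambda=\lambda$. Since $\lambda$ is dominant, $\lambda\perp I$.

Consequently $J=\{\alpha\in S:\langle\alpha,\lambda\rangle>0\}$ is a nonempty subset of $E$, invariant under $\iota$ and $A$. By the definition of $\mathcal L$, some $g\in\Gamma^\circ$ satisfies $\langle\alpha,\lambda(g)\rangle>0$ for all $\alpha\in J$.

### 6.3. Proof of Proposition 6.1

Let $\chi=N\sum_{\alpha\in J}\omega_\alpha$ and $V=V_\chi$, with highest weight vector $v_+$. Since $A$ fixes $\chi$, the representation extends to $G\rtimes A$, with $A$ fixing $v_+$. Since $\iota\chi=\chi$, the module $V$ has a nondegenerate $G$-invariant bilinear form. It is unique up to a scalar, hence symmetric or skew-symmetric.

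The group $A$ preserves this form. Indeed, it can only rescale it, and it fixes the vectors $v_+$ and $\dot w_0v_+$, which pair nontrivially. Here $\dot w_0$ is the representative determined by the pinning. The action of $\Gamma$ is irreducible by Zariski density.

Every weight of $V$ other than $\chi$ has the form $\chi-\sum n_\alpha\alpha$, with all $n_\alpha\ge0$ and $n_\alpha>0$ for some $\alpha\in J$. Write the element $g$ from §6.2 as in (6). Then $\chi(a)^{-n}g^n$ converges to a rank one operator with image $k\,pv_+$. The variety $X$ is the closure of the cone over $Gv_+$, which is irreducible. This is (P).

Let $\gamma\ne1$. Since $J\subset D_\gamma$, we have $w_\gamma\chi=-\pi_\gamma w_{I_\gamma}\chi=-\chi$. Choose $h\in G$ with $h^{-1}\gamma h\in U\dot wU$, where $\dot w$ represents $w_\gamma$. Then
$$(hv_+,\gamma hv_+)=(v_+,\dot wv_+)\ne0.$$
This is (T). ∎

## 7. Proof of Theorem A

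It remains to prove that (3) implies (1), together with the last assertion. Let $\Gamma\le\mathrm{GL}_d(K)$ satisfy (3), with $K$ algebraically closed.

### 7.1. Reduction to a full subgroup

Take the identity component of the Zariski closure of $\Gamma$, divide by its radical, and pass to the adjoint group. The group $\Gamma$ acts on the result with virtually solvable kernel, hence faithfully by (M2). Partition the simple factors into $\Gamma$-orbits. By (M2) again, $\Gamma$ acts faithfully on the product $G=G_1\times\dots\times G_m$ of the factors in one orbit. So $\Gamma$ is a full subgroup of $\tilde G$.

### 7.2. Countable groups

The kernels of the projections $\Gamma^\circ\to G_i$ have trivial intersection. Since $\Gamma^\circ$ is MIF, one of them is trivial. They are conjugate under $\Gamma$, so all are trivial.

Let $\Gamma_1$ be the stabilizer of $G_1$ in $\Gamma$. It has finite index, so it is MIF. The kernel of $\Gamma_1\to\mathrm{Aut}(G_1)$ meets $\Gamma^\circ$ trivially, so it is finite and therefore trivial. By Proposition 5.1, some node $j$ of the diagram $S_1$ of $G_1$ lies in $D_{\gamma|G_1}$ for all $\gamma\in\Gamma_1\setminus\{1\}$.

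For $\gamma\in\Gamma_1$ we have $D_\gamma\cap S_1=D_{\gamma|G_1}$, because classes and cells split as products. For $\gamma\notin\Gamma_1$, the automorphism $\pi_\gamma$ moves $S_1$ off itself, so $S_1\subset D_\gamma$ by Lemma 4.1(a). Thus $j\in E(\Gamma)$. Proposition 6.1 and Theorem 3.1 complete the proof for countable $\Gamma$.

### 7.3. Uncountable groups

Regard $\tilde G$ as defined over the prime field, and put $\Gamma(k)=\Gamma\cap\tilde G(k)$. Every subset of a variety has a countable Zariski dense subset. So there is a countable field $k_0\subset K$ such that $\Gamma(k_0)$ is Zariski dense in $\Gamma$. Call an algebraically closed field $k$ *small* if $k_0\subset k\subset K$ and $|k|<|\Gamma|$.

**Claim.** For each small $k$, some $g\in\Gamma^\circ$ is a generic point of $G$ over $k$.

Let $e(k)$ be the maximum of $\mathrm{trdeg}_k\,k(g)$ over $g\in\Gamma^\circ$. By cardinality, $e(k)\ge1$. This number does not increase when $k$ grows. Enlarge $k$ so that $e=e(k)$ is unchanged by further small extensions; it suffices to prove the claim for this $k$.

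Choose $g_1\in\Gamma^\circ$ of transcendence degree $e$ over $k$, and then $g_2\in\Gamma^\circ$ of transcendence degree $e$ over $\overline{k(g_1)}$. Their loci $Z_1,Z_2$ over $k$ have dimension $e$, and $(g_1,g_2)$ is generic in $Z_1\times Z_2$.

For $f\in\Gamma(k)$, the element $g_1fg_2f^{-1}\in\Gamma^\circ$ is generic in the closure of $Z_1fZ_2f^{-1}$. This irreducible variety therefore has dimension at most $e$. So it equals $Z_1y$ for every $y\in fZ_2f^{-1}$. Thus $Z_1$ is stable under right multiplication by all the sets $fZ_2Z_2^{-1}f^{-1}$. The closed subgroup of $G$ that they generate is infinite and is normalized by the Zariski closure of $\Gamma$. By fullness it equals $G$. Hence $Z_1=G$, proving the claim.

For such a $g$, (M1) shows that the map $\Gamma(k)*\langle t\rangle\to\Gamma$ sending $t$ to $g$ is injective. Let $\Lambda\le\Gamma(k)$, and let $a_i,b_i\in\Gamma(k)$ satisfy the distinctness hypothesis of Lemma 3.4. In a reduced word in $\Lambda$ and the elements $b_i^{-1}ga_i$, no letters $g^{\pm1}$ cancel. So the group they generate meets $\Gamma(k)$ exactly in $\Lambda$. Also $g^{-1}\gamma g\notin\Lambda$ for every nontrivial $\gamma\in\Gamma(k)$.

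These two facts replace Lemmas 3.4 and 3.5 whenever $\Lambda$ and $F$ have cardinality less than $|\Gamma|$, since all the data then lie in $\Gamma(k)$ for some small $k$. Carry out the tasks of §3.3 by transfinite induction of length $|\Gamma|$, taking unions at limit stages. Each task adds finitely many generators or forbidden elements, so the cardinality condition holds at every stage. The resulting coset action is faithful and highly transitive. ∎

## 8. Proof of Corollary B

It suffices to show that $E(\Gamma)\ne\emptyset$. Indeed, each finite subset of $\Gamma$ lies in a countable Zariski dense non-torsion subgroup. That subgroup is then highly transitive by Proposition 6.1 and Theorem 3.1, and hence MIF. So $\Gamma$ is MIF, and Theorem A applies. Since $\Gamma\le G$, we have $\pi_\gamma=\iota$ for all $\gamma$.

**(a)** Let $\gamma\ne1$. In each type we give a node that cannot lie in $I$.

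- *Type $A_n$, node $1$.* Otherwise (R1) gives $I=S$.
- *Type $D_n$, node $2$.* Otherwise the proof of Lemma 5.2 gives $I=\{2,\dots,n\}$. But $\iota_I$ and $\iota$ act differently on $\{n-1,n\}$, contrary to (R1).
- *Type $E_6$, node $2$.* Otherwise $\{2\}$ is a component by (R1). By (R2), $3$ or $5$ lies in $I$, and its component is not $\iota$-stable.
- *Type $E_7$, node $1$.* This was shown in Lemma 5.2.
- *Type $E_8$, node $8$.* Otherwise (R1) and (R2) show in turn that $\{8\}$, $\{6\}$ and $\{4\}$ are components. This contradicts (R2) with $b=2$.

**(b)** For $\gamma\ne1$, choose $X\ne0$ in the Lie algebra of the Zariski closure of $\langle\gamma\rangle$. The centralizer of $\gamma$ fixes $X$. So $g\gamma g^{-1}\mapsto\mathrm{Ad}(g)X$ is a nonzero equivariant morphism $C_\gamma\to\mathfrak g$. It embeds the irreducible module $\mathfrak g^*$ in $k[C_\gamma]$. By Lemma 4.2, the highest root is orthogonal to $I_\gamma$. Hence every simple root not orthogonal to the highest root lies in $E(\Gamma)$.

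**(c)** Case (iii) of Lemma 5.2 does not occur. As in Step 2 of §5, it suffices to show that $D_\gamma\cap D_\delta\ne\emptyset$ for nontrivial $\gamma,\delta$.

The roots of minimal length form one $W$-orbit and generate the character lattice of $T$. So we can conjugate $\gamma$ and $\delta$ separately into $T$ so that $a=\alpha(\gamma)\ne1$ and $b=\alpha(\delta)\ne1$ for the same root $\alpha$. Project $T\langle U_\alpha,U_{-\alpha}\rangle$ to $\mathrm{PGL}_2$. For $g\in\mathrm{SL}_2$,
$$\mathrm{tr}\bigl(\mathrm{diag}(a,1)\,g\,\mathrm{diag}(b,1)\,g^{-1}\bigr)=a+b+(a-1)(b-1)g_{11}g_{22}.$$
This trace is not constant, while the determinant is. So the eigenvalues of $\mathrm{Ad}(cd)$ take infinitely many values on $C_\gamma\times C_\delta$. Lemma 4.3(a) gives $D_\gamma\cap D_\delta\ne\emptyset$.

The statements about $\mathrm{PSL}_n(\mathbb Z)$ and $\mathrm{PGL}_n(F)$ follow from (a). An irreducible lattice as in the corollary projects injectively to a simple factor. By Borel's density theorem, it thus becomes a Zariski dense subgroup of an adjoint simple complex algebraic group. It is not torsion, and if it is cocompact its elements are semisimple. So (b) or (c) applies. ∎
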